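# Termination of flips for generalized log canonical fivefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sequence of flips of projective NQC generalized log canonical pairs of dimension at most five terminates. The main step holds in every dimension: along any sequence of generalized klt flips, the indices of Weil divisors stay bounded in codimension five.

**Contents.** 1. Introduction. 2. A warm-up. 3. Preliminaries. 4. Moving arcs off the singular locus. 5. Nodal curves and log discrepancies. 6. Counting divisors. 7. Boundedness of denominators. 8. Termination. 9. Concluding remark.

## 1. Introduction

The goal of this paper is the following theorem.

**Theorem 1.1.** *Let $(X,B+\mathbf M)$ be a projective NQC generalized log canonical pair over $\mathbb C$. Every sequence of $(K_X+B+\mathbf M_X)$-flips terminates in each of the following cases.*

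1. *$\dim X\le 5$.*
2. *$\dim X=6$, the pair is $\mathbb Q$-factorial and generalized klt with rational coefficients, and $K_X+B+\mathbf M_X$ is pseudo-effective.*
3. *$\dim X=6$ and the maximal rationally connected fibration of $X$ has a one-dimensional base.*

In (1) there is no assumption on positivity or on the choice of the extremal rays. Parts (2) and (3) follow from (1) by known inductive theorems. We deduce (1) from a result in arbitrary dimension.

**Theorem 1.2.** *Let $(X_i,B_i+\mathbf M)$, $i\ge0$, be projective $\mathbb Q$-factorial generalized klt pairs, linked by small birational maps that identify their boundaries. Assume that the log discrepancy of each divisor is non-decreasing in $i$. Then there is an integer $q>0$ such that, for all $i\gg0$,*
$$q\cdot\operatorname{ord}_F(D)\in\mathbb Z$$
*for every Weil divisor $D$ on $X_i$ and every prime divisor $F$ over $X_i$ whose center has codimension at most five.*

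Let us place these results in context. The cone and contraction theorems [F1] and the existence of flips [BCHM], [B] allow one to run the minimal model program for log canonical pairs. Whether every run stops is the main remaining question. Counting divisors of small discrepancy goes back to Shokurov, and was developed in dimension four in [F2] and [AHK]. Termination for fourfolds with rational boundary was completed in [O1]. J. Liu has recently treated fivefold flips (see [T]). We do not use his work, and we claim no priority for the case $\mathbf M=0$. For klt pairs with big boundary, the Cartier indices are bounded by [HQZ], and Hashizume [H] deduced termination in all dimensions.

For generalized pairs, termination was known in dimension three [CTk], in dimension four with rational coefficients [O2], and for uniruled fivefolds with rational coefficients that are not rationally connected [T]. Theorem 1.1 (1) proves [T, Conjecture 1.1] for $m=5$.

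The proof of Theorem 1.2 compares two estimates. First, a large denominator in codimension five produces many divisors of log discrepancy less than $2+\varepsilon$. We find them at the nodes of degenerating curves. Second, the number of such divisors stays bounded along the sequence.

Several ideas are borrowed. Removing contact with exceptional divisors along a minimal model program is the method of Z. Xu [X] and Chen–Tseng [CTs]. Our finite-dimensional space of curves is a variant of Drinfeld's model [D]. The count is a form of the difficulty of [AHK], and the last step is Shokurov's argument [Sh].

Section 2 explains the idea on quotient singularities, and Section 3 lists the results we quote. Sections 4 and 5 prove the first estimate, and Section 6 proves the second. Theorems 1.2 and 1.1 are proved in Sections 7 and 8.

All varieties are defined over $\mathbb C$.

## 2. A warm-up

Consider an isolated terminal singularity $\frac1r(a_1,\dots,a_5)$. For $0<k<r$, the monomial valuation $v_k$ with weights $\{ka_j/r\}$ has log discrepancy $A(v_k)=\sum_j\{ka_j/r\}$. Hence
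$$A(v_k)+A(v_{r-k})=5.$$
If $A(v_k)$ is within $\varepsilon$ of an integer, one of the two summands is less than $2+\varepsilon$. By the pigeonhole principle, this happens for at least $r/\lceil1/\varepsilon\rceil-1$ values of $k$. So the number of such valuations controls $r$.

Geometrically, $v_k$ and $v_{r-k}$ are the two branches of a nodal curve obtained as a limit of annuli in the smooth locus. This description makes sense for arbitrary canonical singularities.

## 3. Preliminaries

**3.1 (Generalized pairs).** We follow [BZ]. The condition NQC means that $\mathbf M=\sum\mu_k\mathbf M_k$, where $\mu_k\ge0$ and the $\mathbf M_k$ are nef Cartier b-divisors. We write $A(F)$ for the log discrepancy of a generalized pair, and $A_X(F)$ for that of $(X,0)$. If $X$ is $\mathbb Q$-factorial, then $A\le A_X$.

**3.2 (Valuations and arcs).** An *integral valuation* is $v=m\operatorname{ord}_F$ with $m\in\mathbb Z_{>0}$. We put $A_X(v)=mA_X(F)$. Note that $A_X(v)\equiv -v(K_X)\pmod{\mathbb Z}$.

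An *arc* is a morphism from $\operatorname{Spec}K[[t]]$, where $K\supset\mathbb C$ is an algebraically closed field. An open subset is *big* if its complement has codimension at least two.

**3.3 (Quoted results).**

(a) [X] The smooth locus of a positive-dimensional klt Fano variety contains a free rational curve.

(b) [La, Theorem 1.1, Corollary 1.4] For a pair $(X,\Delta)$, the function $x\mapsto\operatorname{mld}_x(X,\Delta)$ on closed points is lower semicontinuous and at most $\dim X$.

(c) [ELM] Let $C$ be an irreducible closed cylinder in the arc space of a smooth variety $V$, consisting of arcs centered in a proper closed subset. Then the order along the generic arc of $C$ is an integral valuation $w$, and $A_V(w)\le\operatorname{codim}C$.

(d) [BZ, Lemma 4.5] Any finite set of exceptional divisors with $A\le1$ over a generalized klt pair is the set of exceptional divisors of a projective $\mathbb Q$-factorial model.

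(e) [Ch] Fix $n$ and a vector $\mathbf c=(b_j,\mu_k)$ of positive real numbers. There are rational vectors $\mathbf c^l$ and real numbers $r_l>0$, with $\sum r_l=1$ and $\sum r_l\mathbf c^l=\mathbf c$, which have the following property. If $(X,\sum b_jB_j+\sum\mu_k\mathbf M_k)$ is $\mathbb Q$-factorial, generalized lc and of dimension $n$, then it remains generalized lc when $\mathbf c$ is replaced by any $\mathbf c^l$.

(f) [LMT], [T, Proposition 2.1] Assume that flips of projective $\mathbb Q$-factorial NQC generalized klt pairs terminate in dimension less than $n$. Then an infinite sequence of flips of projective NQC generalized lc $n$-folds gives rise to one of projective $\mathbb Q$-factorial NQC generalized klt $n$-folds.

## 4. Moving arcs off the singular locus

Here we deform arcs whose contact orders are sufficiently divisible. We begin with a single contraction.

**Lemma 4.1.** *Let $V$ be klt, and let $\pi:V'\to V$ be a projective birational morphism with a prime exceptional divisor $S$, such that $(V',S)$ is plt and $-S$ is $\pi$-ample. Let $V^\circ\subset V_{\rm reg}$ be a big open subset of $V$. Then there are a dense open subset $S^\circ\subset S$ and an integer $e>0$ with the following property.*

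*Let $\gamma$ be an arc on $V'$, centered in $S^\circ$, whose contact order $m$ with $S$ is finite and divisible by $e$. Then $\pi\circ\gamma$ is the restriction to $s=0$ of a morphism $\varphi:\operatorname{Spec}K[[s,t]]\to V$ which maps the punctured spectrum into $V^\circ$.*

*Proof.* We may assume that $V$ is affine. Put $\mathfrak a_k=\{h\in\mathcal O(V):\operatorname{ord}_Sh\ge k\}$ and
$$\mathcal V=\operatorname{Spec}\bigoplus_{k\in\mathbb Z}\mathfrak a_k\tau^{-k}\longrightarrow\mathbb A^1_\tau .$$
This family is flat and $\mathbb G_m$-equivariant. It is $V\times\mathbb G_m$ over $\tau\ne0$, and its central fiber $V_0=\operatorname{Spec}\bigoplus\mathfrak a_k/\mathfrak a_{k+1}$ is normal. Let $V_0^\circ$ be the smooth locus of $V_0$ minus the closure of $(V\setminus V^\circ)\times\mathbb G_m$. It is a big invariant open subset, and $\mathcal V\to\mathbb A^1$ is smooth along it.

**Step 1.** Let $C$ be a general fiber of $V_0\to\pi(S)$. It is the orbifold cone over a Kollár component of a transversal slice of $V$. Hence its projective completion $P=\operatorname{Proj}\mathcal O(C)[z]$, where $\deg z=1$, is a klt Fano variety (see [LX, §2]).

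The map $(C\times\mathbb A^1)\setminus\{0\}\to P$ is a $\mathbb G_m$-torsor over a big open subset. By 3.3 (a), $P_{\rm reg}$ contains a free rational curve, and a general deformation of it avoids any given subset of codimension two. Lifting such a curve to the torsor and projecting to $C$, we obtain a homogeneous morphism
$$\varphi_0:\mathbb A^2\setminus\{0\}\to V_0^\circ$$
of some degree $e>0$.

The equivariant bundle $\varphi_0^*T_{V_0}$ descends to a bundle $\mathcal T$ on $\mathbb P^1$. It is nef, because it is obtained from the pull-back of $T_P$ and from trivial bundles by extensions and quotients. So the deformations of $\varphi_0$ with nef $\mathcal T$ cover a dense invariant open subset of $V_0$. Let $S^\circ$ be the corresponding open subset of $S$, intersected with $V'_{\rm reg}$. Composing with $(s,t)\mapsto(s^k,t^k)$ gives such morphisms in every degree divisible by $e$.

**Step 2.** The arc $\gamma$ defines an equivariant formal curve in $\mathcal V$ over $\tau=\theta^m$ by
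$$h\tau^{-k}\longmapsto\theta^{-mk}(\gamma^*h)(\theta t)\in K[t^{\pm1}][[\theta]].$$
By Step 1, its reduction modulo $\theta$ is the restriction to $s=0$ of some $\varphi_0$ of degree $m$, defined over $K$, with nef $\mathcal T$.

We extend $\varphi_0$, order by order in $\theta$, to an equivariant formal map to $\mathcal V$ over $\tau=\theta^m$ which agrees with this curve on $s=0$. The obstruction at order $j\ge1$ lies in $H^1(\mathbb P^1,\mathcal T(j-1))=0$.

Each $h\in\mathcal O(V)$ now pulls back to a series $\sum_jh_j(s,t)\theta^j$, where $h_j$ is a form of degree $j$. Setting $\theta=1$ defines $\varphi$.

For $h\in\mathfrak a_k$, the series $\varphi^*h$ has order at least $mk$. Its term of degree $mk$ is the pull-back by $\varphi_0$ of the class of $h$ in $\mathfrak a_k/\mathfrak a_{k+1}$. As $h$ runs through the ideal of $V\setminus V^\circ$, these forms have no common zero on $\mathbb P^1$. So $\varphi$ maps the punctured spectrum into $V^\circ$. ∎

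Now let $Y$ be an affine $\mathbb Q$-factorial klt variety, and let $Y_0\to Y$ be a projective log resolution which is an isomorphism over $Y_{\rm reg}$. Run a minimal model program over $Y$, with ample scaling, for $Y_0$ and its reduced exceptional divisor. By [B, Theorem 1.8], it contracts all exceptional divisors. Since $Y$ is $\mathbb Q$-factorial, it has the form
$$Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_\ell=Y.$$

**Lemma 4.2.** *There are big smooth open subsets $U_j\subset Y_j$ and integers $e_j>0$, with $U_\ell=Y_{\rm reg}$, which have the following property.*

*Call an arc on $Y$ with generic point in $Y_{\rm reg}$ $j$-good if its lift to $Y_j$ is centered in $U_j$ and has contact order divisible by $e_j$ with every exceptional prime divisor of $Y_j\to Y$. Then a $j$-good arc, $j<\ell$, is either $(j+1)$-good, or extends to a morphism $\varphi:\operatorname{Spec}K[[s,t]]\to Y_{j+1}$ such that*

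- *the punctured spectrum is mapped into $U_{j+1}$, and*
- *on the punctured spectrum, the pull-back of each exceptional prime divisor is divisible by $e_{j+1}$.*

*Proof.* We use descending induction, starting with $e_\ell=1$. For a flip, put $e_j=e_{j+1}$ and remove the flipped locus from $U_{j+1}$.

Suppose that $Y_j\to Y_{j+1}$ contracts a divisor $E$, and let $G=\sum G_i$ be the sum of the other exceptional divisors. Near the generic point of the image of $E$, write $kG_i=\operatorname{div}g_i$. Let $V$ be the normalization of this neighborhood in the field obtained by adjoining $(ke_{j+1})$-th roots of the $g_i$. Let $V'\to V$ be the corresponding normalization of $Y_j$, and let $S$ be the reduced preimage of $E$.

Then $V$ is a crepant cover of the klt pair $(Y_{j+1},(1-1/e_{j+1})G)$. Similarly, $(V',S)$ is a crepant cover of the plt pair $(Y_j,E+(1-1/e_{j+1})G)$. The components of $S$ are disjoint and the fibers of $V'\to V$ are connected, so $S$ is irreducible after shrinking $V$.

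Apply Lemma 4.1, taking for $V^\circ$ the smooth part of the preimage of $U_{j+1}$. Choose a dense open subset $E^\circ$ of $E\setminus G$ in the image of $S^\circ$. Choose a multiple $e_j$ of $e_{j+1}$ so divisible that arcs centered in $E^\circ$, with contact order divisible by $e_j$, lift to arcs as in Lemma 4.1. Finally, choose $U_j$ so that $U_j\cap E\subset E^\circ$ and $U_j\setminus E$ maps into $U_{j+1}$. The divisibility assertion holds because $V$ has ramification index $e_{j+1}$ along each $G_i$. ∎

## 5. Nodal curves and log discrepancies

The next theorem replaces the identity of Section 2.

**Theorem 5.1.** *Let $Y$ be a $\mathbb Q$-factorial variety with canonical singularities. Let $E$ be a prime divisor over $Y$, let $D$ be a Weil divisor on $Y$, and let $a$ be a positive integer with $a\operatorname{ord}_E(D)\notin\mathbb Z$. Then there are integral valuations $v_+$ and $v_-$, with a common center $Z\supset c_Y(E)$, such that*
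$$v_\pm(D)\equiv\pm a\operatorname{ord}_E(D),\qquad A_Y(v_\pm)\equiv\pm aA_Y(E)\pmod{\mathbb Z},$$
*and*
$$A_Y(v_+)+A_Y(v_-)\le\operatorname{codim}_YZ.$$

*Proof.* Put $n=\dim Y$. We may assume that $Y$ is affine, that $D$ is effective, and that $kD$ and $kK_Y$ are principal for some $k>0$. Embed $Y$ in $\mathbb A^n_x\times\mathbb A^c_y$ so that $x:Y\to\mathbb A^n$ is finite. Let $R=\operatorname{div}(dx_1\wedge\dots\wedge dx_n)$, and write $kD=\operatorname{div}\psi$ and $kR=\operatorname{div}\rho$.

Choose polynomials $F=(F_1,\dots,F_c)$ which vanish on $Y$ and generate its ideal at the generic point. Let $J=\partial F/\partial y$ and $Q=\det J$. After multiplying $F_1$ by a lift of $\psi\rho$, we may assume that $\psi\rho$ divides $Q$ on $Y$.

The scheme $\{F=0\}$ is étale over $\mathbb A^n$ where $Q\ne0$. Hence $\operatorname{Sing}Y\subset\{Q=0\}$. Moreover $Q^b=g+g'$ for some $b$, where $g$ vanishes on $Y$ and $g'$ vanishes on the other components of $\{F=0\}$. Fix $N>\max(b,1)$.

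**Step 1 (a finite-dimensional model).** Consider the plane curves $C_\sigma=\{\xi\eta=\sigma\}$, $\sigma\in\mathbb A^1$. For $d>0$, let $\mathcal Z$ be the scheme of finite type parametrizing the following data:

- a value $\sigma$ and an effective Cartier divisor $\Delta\subset C_\sigma$ of degree $d$, with ideal $I$;
- elements $\bar x\in(\mathcal O/I^{N+1})^n$ and $\bar y\in(\mathcal O/I^N)^c$.

We require that $(\bar x,\bar y)$ define a map to $Y$ modulo $I^N$, that $Q(\bar x,\bar y)$ generate $I/I^N$, and that $\operatorname{adj}(J)F\equiv0\pmod{I^{N+1}}$. The last condition does not depend on the lift of $\bar y$.

Take a geometric point of $\mathcal Z$, and lift $\bar x,\bar y$ to elements $x,\tilde y$ over the completion of $C_\sigma$ along $\Delta$. Put $f=Q(x,\tilde y)$ and $y=\tilde y+f^N\zeta$. After multiplication by $f^{-N-1}\operatorname{adj}(J)$, the equation $F(x,y)=0$ takes the form
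$$\zeta=\zeta_0+f^{N-1}H(\zeta)$$
with $H$ polynomial. So it has a unique solution. Each branch of $(x,y)$ maps to $Y$, since otherwise $Q^b=g$ would lie in $I^N$ on that branch.

Thus every lift $x$ of $\bar x$ gives a map $\gamma$ from the completed curve to $Y$. We say that $\gamma$ *represents* the point. Conversely, a family of such maps with $\operatorname{div}(Q\circ\gamma)=\Delta$ defines a morphism to $\mathcal Z$. A point is *clean* if $\sigma\ne0$ and $\gamma(\Delta)\subset Y_{\rm reg}$. This is an open condition.

Since $\psi\rho$ divides $Q$, the functions $\psi$ and $\rho$ cut out relative Cartier divisors $\Delta_\psi,\Delta_\rho\le\Delta$ over $\mathcal Z$. In particular, $\lambda=\frac1k\deg\Delta_\rho$ is locally constant.

**Step 2 (a nodal limit of clean points).** Apply Lemma 4.2 to a resolution $Y_0$ on which $E$ is a divisor. This is possible because $c_Y(E)\subset\operatorname{Sing}Y$. Let $K=\overline{\mathbb C(E)}$, and let $\operatorname{Spec}K[[z]]\to Y_0$ be the arc given by completion at the generic point of $E$. Choose $r>a$ divisible by $ke_0$. Put
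$$\xi=u^r,\quad \eta=w^r,\quad s=uw,\quad z=(u^a+w^{r-a})^r.$$
Then $z$ is invariant under the action $\frac1r(1,-1)$, so it lies in $K[[s,\xi,\eta]]/(\xi\eta-s^r)$. For a suitable $d$, we get a $K[[s]]$-point of $\mathcal Z$ with $\sigma=s^r$. Let $o\in\mathcal Z$ be the image of its closed point. At $o$ we have $z=\xi^a+\eta^{r-a}$.

On the generic fiber, every zero of $z$ has multiplicity divisible by $r$. So the generic fiber is represented by $0$-good arcs.

Suppose that a point with $\sigma\ne0$ is represented by $j$-good arcs. Deform those which are not $(j+1)$-good by Lemma 4.2, and keep the others constant. By Weierstrass preparation, $Q$ defines a finite flat divisor on this family. We thus obtain a point of $\mathcal Z$ over a power series ring whose geometric generic fiber is represented by $(j+1)$-good arcs. By induction, $o$ is a specialization of a clean point $o'$.

**Step 3 (a lower bound for the dimension).** Let $\mathcal J$ parametrize triples $(\sigma,\Delta,\gamma)$, where $\sigma\ne0$ and $\gamma:(N+1)\Delta\to Y_{\rm reg}$ is a map such that $Q\circ\gamma$ generates $I/I^{N+1}$. Locally, $\mathcal J$ is cut out by $d$ equations in a smooth scheme of dimension $1+d+n(N+1)d$.

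A non-empty fiber of $\mathcal J\to\mathcal Z$ is a torsor under the kernel of
$$dx:\gamma^*T_Y\otimes I^N/I^{N+1}\to(I^N/I^{N+1})^n.$$
This kernel has the same length as the cokernel, and that length is at most $\lambda$.

The point $o'$ lies in the image of $\mathcal J$. So $o$ lies on an irreducible closed subset $\mathcal W\subset\mathcal Z$, with clean generic point, of dimension at least $1+n(N+1)d-\lambda$. Let $\mathcal B$ be a component of $\mathcal W\cap\{\sigma=0\}$ through $o$. Then
$$\dim\mathcal B\ge n(N+1)d-\lambda.\tag{5.1}$$

**Step 4 (the congruences).** At a clean point, all multiplicities of $\Delta_\psi$ are divisible by $k$. By specialization, the same holds on all of $\mathcal W$ at the smooth points of $C_\sigma$.

The degree of the restriction of $\Delta_\psi$ to each line of $C_0$ is constant on $\mathcal B$. At $o$ the two degrees are $a\operatorname{ord}_E\psi$ and $(r-a)\operatorname{ord}_E\psi$. Hence, at every point of $\mathcal B$, the orders of $\psi$ on the two branches of the node are congruent to $\pm a\operatorname{ord}_E\psi$ modulo $k$. The same argument applies to $\rho$. In particular, the node belongs to $\Delta$.

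Over the geometric generic point of $\mathcal B$, let $d_\pm$ be the multiplicities of $\Delta$ on the two branches. Let $p_j$ be the other points of $\Delta$, with multiplicities $d_j$. Then $d=d_++d_-+\sum d_j$.

Lift $\bar x$ generically: add to a fixed lift an element of $(I^{N+1})^{\oplus n}$ whose coefficients are independent indeterminates. We obtain arcs $\gamma_\alpha$ on $Y$, where $\alpha$ runs over $+$, $-$ and the indices $j$. The closure of $x\circ\gamma_\alpha$ in the arc space of $\mathbb A^n$ is a cylinder, say of codimension $c_\alpha$.

Since $x$ is finite, 3.3 (c) shows that the order $v_\alpha$ along $\gamma_\alpha$ is an integral valuation, and that
$$c_\alpha\ge A_Y(v_\alpha)+v_\alpha(R).\tag{5.2}$$
We also have $\sum_\alpha v_\alpha(R)=\lambda$. The valuations $v_\pm$ satisfy the required congruences. Their common center $Z$ is the closure of the image of the node. It contains $c_Y(E)$, because $o\in\mathcal B$.

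**Step 5 (an upper bound).** Take $N'\gg N$. Truncate $x$ modulo $I^{N'}$ at the points $p_j$, and modulo
$$(\xi,\eta)I^{N'}=(\xi^{N'd_++1},\eta^{N'd_-+1})$$
at the node. Let $L$ be the field generated over $\mathbb C$ by the coordinates of the $p_j$ and the coefficients of these truncations.

The coefficients of $y\circ\gamma_\alpha$ are algebraic over those of $x\circ\gamma_\alpha$, and together they determine $\Delta$. So, for large $N'$, the function field of $\mathcal B$ is algebraic over $L$. The same then holds for the $n(N'-N-1)d+n$ indeterminates which occur in the truncations. By (5.1),
$$\operatorname{trdeg}L\ge nN'd+n-\lambda.$$

On the other hand, the two truncations at the node have the same constant term, and this term has transcendence degree $\dim Z$. Therefore
$$\operatorname{trdeg}L\le\sum_j(1+nN'd_j-c_j)+\sum_\pm\bigl(n(N'd_\pm+1)-c_\pm\bigr)-\dim Z.$$
Comparing the two bounds and using (5.2), we get
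$$A_Y(v_+)+A_Y(v_-)+\sum_j\bigl(A_Y(v_j)-1\bigr)\le n-\dim Z.$$
Since $Y$ is canonical, $A_Y(v_j)\ge1$. This proves the theorem. ∎

Let $Y$ be terminal and $0<\varepsilon<1/2$. We write $\mathcal T(Y)$ for the set of prime divisors $F$ over $Y$ with $A_Y(F)=2$ and center of codimension three. We write $\mathcal N_\varepsilon(Y)$ for the set of those $F\notin\mathcal T(Y)$ with $A_Y(F)<2+\varepsilon$ and center of codimension at least three.

**Corollary 5.2.** *Let $Y$ be $\mathbb Q$-factorial and terminal, let $D$ be a Weil divisor, and let $E$ be a prime divisor over $Y$ whose center has codimension at most five. The order $h$ of $\operatorname{ord}_E(D)$ in $\mathbb Q/\mathbb Z$ satisfies*
$$h\le\lceil1/\varepsilon\rceil\,\bigl(4\,\#\mathcal N_\varepsilon(Y)+1\bigr).$$

*Proof.* By the pigeonhole principle, there are at least $h/\lceil1/\varepsilon\rceil-1$ integers $0<a<h$ such that $aA_Y(E)$ is at distance less than $\varepsilon$ from $\mathbb Z$.

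For each of them, Theorem 5.1 gives $A_Y(v_\pm)=m_\pm\pm\phi$, with $m_\pm\in\mathbb Z$, $|\phi|<\varepsilon$ and $m_++m_-\le5$. So one of the two valuations, say $v=m\operatorname{ord}_F$, has $A_Y(v)<2+\varepsilon$.

Since $v(D)\notin\mathbb Z$, the center $Z$ lies in $\operatorname{Sing}Y$. Thus $\operatorname{codim}Z\ge3$, $A_Y(F)>1$ and $m\le2$. If $\operatorname{codim}Z=3$, then Theorem 5.1 gives $A_Y(v)<2$. In all cases $F\in\mathcal N_\varepsilon(Y)$.

Finally, $v(D)$ determines $a$ up to sign modulo $h$. So each $F$ arises from at most four values of $a$. ∎

## 6. Counting divisors

In this section we bound $\mathcal N_\varepsilon$ on suitable terminal models. For a smooth variety $U$, put $w(U)=\dim\operatorname{gr}^W_4H^3(U,\mathbb Q)$.

**Lemma 6.1.** *If $Y$ is projective and terminal, then $w(Y_{\rm reg})\le\#\mathcal T(Y)$.*

*Proof.* Remove a closed subset of codimension at least four so that the singular locus becomes a disjoint union of smooth codimension three strata $\Sigma$, along which $Y$ is topologically locally trivial. This does not change $IH^3$. We obtain an exact sequence
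$$IH^3(Y,\mathbb Q)\to H^3(Y_{\rm reg},\mathbb Q)\to\bigoplus_\Sigma H^3(L_\Sigma,\mathbb Q)^{\pi_1(\Sigma)},$$
where $L_\Sigma$ is the five-dimensional transversal link. The first term is pure of weight three. So it suffices to bound the last term.

The space $H^3(L_\Sigma,\mathbb Q)$ is dual to $H^2(L_\Sigma,\mathbb Q)$. Since the singularities are rational, the latter is the local class group tensored with $\mathbb Q$ (see [Fl, §6]). Local divisor classes are defined on étale neighborhoods. Hence the monodromy is finite, and the invariants have dimension $\operatorname{rank}\operatorname{Cl}(\mathcal O^h_{Y,p})$, where $p$ is the generic point of $\Sigma$.

Choose an étale neighborhood of $p$, with the same residue field, on which generators of this class group are defined. Take a small $\mathbb Q$-factorialization of it. By the base point free theorem, a divisor which has degree zero on every curve over $p$ is $\mathbb Q$-Cartier at $p$. So the number of these curves is at least the rank above.

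Each such curve is a codimension two point of a terminal variety, hence a smooth point. Blowing it up gives a divisor with $A_Y=2$ centered at $p$. Distinct curves give distinct divisors over $Y$, since the residue field of $p$ was not extended. ∎

**6.2 (Terminal models).** We place ourselves in the situation of Theorem 1.2, and write $A_i$ for the log discrepancy function of the $i$-th pair.

There is an $\varepsilon_0\in(0,1/2)$ such that $A_0>\varepsilon_0$ and only finitely many exceptional divisors have $A_0<1+\varepsilon_0$. Let $\mathcal E$ consist of these divisors and the components of $B_0$. For $F\in\mathcal E$, put $\alpha(F)=\lim_iA_i(F)\in(0,\infty]$.

Choose $0<\varepsilon<\varepsilon_0$ so that no number $k\alpha(F)$, $k\in\mathbb Z_{>0}$, lies in $(1,1+\varepsilon]$. After discarding finitely many terms of the sequence, we have for all $i$, all $k$ and all $F\in\mathcal E$:
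$$k\alpha(F)\le1\ \Rightarrow\ kA_i(F)\le1,\qquad k\alpha(F)>1\ \Rightarrow\ kA_i(F)>1+\varepsilon.\tag{6.1}$$

By 3.3 (d), we can extract the exceptional divisors with $\alpha\le1$, one at a time, on $\mathbb Q$-factorial models. This gives $\widetilde X_i\to X_i$. The varieties $\widetilde X_i$ are isomorphic in codimension one. Every exceptional divisor over $\widetilde X_i$ has $A_i>1+\varepsilon$. In particular, $\widetilde X_i$ is terminal.

**Proposition 6.3.** *The numbers $\#\mathcal N_\varepsilon(\widetilde X_i)$ are bounded.*

*Proof.* Put $Y=\widetilde X_0$ and $Y'=\widetilde X_i$. The constants $C_1,C_2,\dots$ below do not depend on $i$.

Let $S_j$ be the divisors in $\mathcal E$ with $\alpha\le1$. They include all boundary components on $Y$ and on $Y'$. Put $m_j=\lfloor1/\alpha(S_j)\rfloor$.

Let $U$ be a common big smooth open subset of $Y$ and $Y'$. Let $p$ be the number of codimension two components of $Y\setminus U$. Let $p_j$ be the number of prime divisors on the normalization of $S_j\subset Y$ which lie over $Y\setminus U$. Define $p'$ and $p_j'$ on $Y'$ in the same way.

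Among the prime divisors which are not centered in $U$, let $\nu$ be the number with $A_0<2+\varepsilon$, and let $\nu'$ be the number with $A_i<2+\varepsilon$. Then $\nu'\le\nu$.

**Step 1.** We claim that
$$\nu\le C_1+p+\sum_j(m_j-1)p_j.\tag{6.2}$$

Fix a log resolution of the pair on $Y$ to which $\mathbf M$ descends and on which the $S_j$ are disjoint. Let $\Theta=\sum\Theta_l$ be the sum of the $S_j$ and the exceptional divisors. For any $F$,
$$A_0(F)=A_\Theta(F)+\sum_lA_0(\Theta_l)\operatorname{ord}_F\Theta_l.$$
Here $A_\Theta$ is the log discrepancy with respect to the reduced boundary $\Theta$. It is a non-negative integer, and it vanishes only for toroidal $F$.

It follows that a divisor with $A_0<2+\varepsilon$ which is centered in the exceptional locus is toroidal. There are finitely many of these.

Any other exceptional divisor with $A_0<2+\varepsilon$ has a center $\Gamma$ of codimension two. If $\Gamma$ lies on no $S_j$, the divisor is the blow-up of $\Gamma$. If $\Gamma\subset S_j$, it is obtained by $k$ successive blow-ups along the strict transform of $S_j$, and its log discrepancy is $1+kA_0(S_j)$. By (6.1), $k\le m_j$. This proves (6.2).

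**Step 2.** We claim that
$$\nu'\ge\#\mathcal N_\varepsilon(Y')+\#\mathcal T(Y')+p'+\sum_j(m_j-1)p_j'.\tag{6.3}$$

The divisors in $\mathcal N_\varepsilon(Y')$ and $\mathcal T(Y')$ are centered in $\operatorname{Sing}Y'$, and $A_i\le A_{Y'}$. So they are counted in $\nu'$.

Let $\Gamma'$ be a codimension two component of $Y'\setminus U$. Its blow-up has $1<A_i\le2$. If $m_j\ge2$, then $S_j$ has coefficient at least $1/2$ in the boundary on $Y'$. Hence at most one such $S_j$ contains $\Gamma'$, and it is smooth at the generic point of $\Gamma'$. In that case the first $m_j$ blow-ups along $S_j$ all have $A_i\le2$. This proves (6.3).

**Step 3.** We have exact sequences of mixed Hodge structures
$$H^3(U)\to\mathbb Q(-2)^{p}\to H^4(Y_{\rm reg}),\qquad H^3(Y'_{\rm reg})\to H^3(U)\to\mathbb Q(-2)^{p'}.$$
Together with Lemma 6.1, they give
$$p\le C_2+w(U)\le C_2+\#\mathcal T(Y')+p'.$$

Apply the same argument to $H^1$ and to the normalizations of $S_j$. The first cohomology of the smooth locus of a normal projective variety is pure of weight one. So we get $p_j\le C_3+p_j'$.

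Substituting these bounds in (6.2) and comparing with (6.3), we obtain
$$\#\mathcal N_\varepsilon(Y')\le C_1+C_2+C_3\sum_j(m_j-1).\qquad∎$$

## 7. Boundedness of denominators

*Proof of Theorem 1.2.* Put $n=\dim X_i$. We say that a $\mathbb Q$-factorial variety *satisfies $P(q)$* if $q\operatorname{ord}_F(D)\in\mathbb Z$ for all Weil divisors $D$ and all $F$ with center of codimension at most five. By Corollary 5.2 and Proposition 6.3, all the $\widetilde X_i$ satisfy $P(q)$ for a single $q$.

The morphism $\widetilde X_i\to X_i$ is a composite of a fixed number of contractions $\pi:V'\to V$ between $\mathbb Q$-factorial varieties. Each has a single exceptional divisor $E$, and $-E$ is $\pi$-ample. So it is enough to prove the following: if $V'$ satisfies $P(q)$, then $V$ satisfies $P(q')$, with $q'$ depending only on $q$, $n$ and $\varepsilon$.

Write $\pi^*D=D'+cE$, where $D'$ is the strict transform. If $\pi(E)$ has codimension greater than five, then $\operatorname{ord}_FE=0$ for all relevant $F$, and we may take $q'=q$. Otherwise we must bound the denominator of $c$.

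Let $B^\circ$ be the crepant boundary on $V'$ with the component $E$ removed. Then
$$K_{V'}+E+B^\circ+\mathbf M_{V'}\equiv_VA_i(E)\,E.$$
Let $G$ be a component of a general fiber of $E^\nu\to\pi(E)$, where $E^\nu$ is the normalization. Let $C\subset G$ be a general complete intersection curve. The different on $E^\nu$ is effective [F1, §14]. Both $B^\circ$ and $\mathbf M_{V'}$ have non-negative degree on $C$. Therefore
$$-K_G\cdot C\ge A_i(E)(-E\cdot C)>\varepsilon(-E\cdot C).$$
By Miyaoka–Mori [MM, Theorem 5], a general point of $G$ lies on a rational curve $\Lambda$ with $-E\cdot\Lambda\le2n/\varepsilon$.

Take a resolution of $V'$ which is an isomorphism over the smooth locus. An exceptional divisor which meets the strict transform of $\Lambda$ has a center whose image in $V$ contains $\pi(E)$. So this center has codimension at most five.

By $P(q)$, both $qD'\cdot\Lambda$ and $qE\cdot\Lambda$ are integers. Thus $c=-(D'\cdot\Lambda)/(E\cdot\Lambda)$ has denominator at most $2nq/\varepsilon$. We may take $q'=q\cdot\lceil2nq/\varepsilon\rceil!$. ∎

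## 8. Termination

We first extend 3.3 (b) to generalized pairs.

**Lemma 8.1.** *For a projective $\mathbb Q$-factorial generalized klt pair $(X,B+\mathbf M)$, the minimal log discrepancy is lower semicontinuous on closed points and at most $\dim X$.*

*Proof.* Let $\pi:W\to X$ be a log resolution to which $\mathbf M$ descends, and let $B_W$ be the crepant sub-boundary. Choose an ample divisor $H$ on $X$ and an exceptional divisor $G\ge0$ such that $\pi^*H-G$ is ample.

For small $\delta>0$, take a general effective divisor
$$\Theta\sim_{\mathbb R}\mathbf M_W+\delta(\pi^*H-G)$$
with coefficients less than $\delta$. The ordinary pair $(X,B+\pi_*\Theta)$ has the simple normal crossing crepant pull-back $B_W+\Theta+\delta G$. As $\delta\to0$, its minimal log discrepancy function converges uniformly to that of $(X,B+\mathbf M)$. Now apply 3.3 (b). ∎

*Proof of Theorem 1.1.* We start with (1). By 3.3 (f) and induction on $n\le5$, it suffices to exclude an infinite sequence of flips
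$$X_i\to Z_i\leftarrow X_{i+1}$$
of projective $\mathbb Q$-factorial NQC generalized klt $n$-folds. Recall that $A_i(F)\le A_{i+1}(F)$. The inequality is strict exactly when $F$ is centered in the flipping locus, or equivalently in the flipped locus.

**Step 1.** Since $n\le5$, Theorem 1.2 applies to all divisors $F$. By 3.3 (e), we can write $A_i=\sum_lr_lA_i^l$, where $A_i^l\ge0$ is the log discrepancy for a fixed rational coefficient vector. By Theorem 1.2, all the $A_i^l$ with $i\gg0$ take values in $\frac1{q'}\mathbb Z_{\ge0}$ for a single $q'$. Hence only finitely many numbers $A_i(F)$ lie in any bounded interval.

**Step 2.** We now follow [Sh]. Let $a_i$ be the least log discrepancy of a divisor centered in the $i$-th flipping locus. By Lemma 8.1, $a_i\le n$. By Step 1, we may assume that $a_i\ge a$ for all $i$, with equality for infinitely many $i$.

Let $d$ be maximal such that infinitely many flipping loci contain a $d$-dimensional center of a divisor with $A_i=a$. We may assume that no flipping locus contains such a center of larger dimension.

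Let $W_i\subset X_i$ be the closure of the union of all $d$-dimensional subvarieties whose generic point has minimal log discrepancy at most $a$. At a general closed point of a $d$-dimensional subvariety, the minimal log discrepancy exceeds the one at the generic point by $d$. So Lemma 8.1 shows that every $d$-dimensional subvariety of $W_i$ has minimal log discrepancy at most $a$ at its generic point.

Every divisor centered in the flipped locus has $A_{i+1}>a$. Hence $W_{i+1}$ meets the flipped locus in dimension less than $d$. It follows that the components of $W_{i+1}$ are the strict transforms of those components of $W_i$ which do not lie in the flipping locus. For $i\gg0$ their number is constant. Then $W_i$ and $W_{i+1}$ have the same image $\overline W_i$ in $Z_i$.

If $d=0$, this means that $W_i$ avoids the flipping locus for $i\gg0$, a contradiction.

Suppose that $d>0$. Let $\rho_d$ denote the dimension of the span of the algebraic cycles in $H_{2d}(\,\cdot\,,\mathbb Q)$. The morphism $W_{i+1}\to\overline W_i$ is an isomorphism outside closed subsets of dimension less than $d$. So
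$$\rho_d(W_i)\ge\rho_d(\overline W_i)=\rho_d(W_{i+1}).$$
If the flipping locus contains a $d$-dimensional subvariety of $W_i$, this subvariety is contracted, and the inequality is strict. This happens infinitely often, which is impossible. We have proved (1).

For (2), the pair has a minimal model by [O3], hence a weak Zariski decomposition. By [HM], applied over a point, such a decomposition together with termination in smaller dimension implies termination.

For (3), [T, Theorem 1.2 (1)] proves termination in dimension $n$ when the maximal rationally connected fibration is over a curve, assuming termination for projective $\mathbb Q$-factorial NQC generalized klt pairs of dimension less than $n$. For $n=6$ this assumption holds by (1). ∎

## 9. Concluding remark

We have not proved termination in general in dimension six or more, and the number five in Corollary 5.2 is sharp. For odd $r$, the singularity $\frac1r(2,-1,1,-1,1,-1)$ has index $r$, while every divisor centered at its singular point has log discrepancy greater than $5/2$. Theorem 5.1 holds in all dimensions. To go further by this method, one needs a version of Proposition 6.3 for larger log discrepancies.
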